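\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\adj}{adj}
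\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Char}{char}
\newcommand{\LC}{\textup{(LC2)}}
\newcommand{\BSD}{\textup{(BSD2)}}
\newcommand{\Heeg}{\textup{(heegner)}}
\newcommand{\Sur}{\textup{(surjectivity)}}

\title{The Heegner point main conjecture at the prime $2$\\ and quadratic twists over quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve with surjective mod-$2$ representation, and let $K$ be a Heegner field for $E$. When $E$ has good ordinary reduction at $2$, we prove Perrin-Riou's Heegner point main conjecture for $p=2$ as an equality of ideals in the Iwasawa algebra. The rank of $E(K)$, the class number of $K$ and the decomposition of $2$ in $K$ are arbitrary. The same argument gives a $2$-converse theorem for twists by ring class characters of $2$-power order. Applied to quartic characters, it shows that a positive proportion of the quadratic twists of $E$ over a quadratic field $F$ have rank one. For imaginary $F$ and, for instance, squarefree minimal discriminant, ranks zero and one each have density $1/2$ among the twists unramified at $2$ and at the bad primes of $E$ and $F$. The proof uses OpenAI's $2$-converse and $2$-primary Birch--Swinnerton-Dyer formula over $\Q$ for one pair of quadratic twists, and transports them along tame anticyclotomic deformations.
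\end{abstract}

\tableofcontents

\section{Introduction and main results}
\subsection{Perrin-Riou's conjecture and notation}
Perrin-Riou \cite{PR} conjectured that the index of the Heegner points in the anticyclotomic $\Z_p$-tower determines the characteristic ideal of the torsion of the dual Selmer group. For odd $p$ this statement underlies much of what is known about Heegner points, including converse theorems and Kolyvagin's nonvanishing conjecture \cite{BCGS}. At $p=2$, Sun \cite{Sun} recently obtained nonzero Kolyvagin classes from genus points on simultaneous quadratic twists, when a certain local index vanishes. We use such twists as base points and prove the main conjecture itself.

Let $E/\Q$ be an elliptic curve with conductor $N$, minimal discriminant $\Delta_E$ and newform $f$. Put $V=E[2]$. Throughout, we assume
\begin{description}
\item[\Sur] the map $G_\Q\to\operatorname{Aut}(V)\simeq S_3$ is surjective.
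\end{description}
Let $K=\Q(\sqrt D)$ have discriminant $D$ prime to $N$. Write $N=N^+N^-$, where the primes of $N^+$ split in $K$ and those of $N^-$ are inert. Whenever $K$ is fixed, we assume
\begin{description}
\item[\Heeg] $D<-4$, the integer $N^-$ is a squarefree product of an even number of primes, and $\ord_\ell\Delta_E$ is odd for every $\ell\mid N^-$.
\end{description}
The classical Heegner hypothesis is the case $N^-=1$. Comparing ramification shows that $K\ne\Q(\sqrt{\Delta_E})$. Hence $G_K$ also maps onto $S_3$, and $E$ has no point of order two over an abelian extension of $K$.

Let $X$ be the Shimura curve of discriminant $N^-$ and level $N^+$, so that $X=X_0(N)$ if $N^-=1$. A \emph{parametrization} is a nonconstant map $\varphi:X\to E$ over $\Q$ such that $\varphi\circ T_q=a_q(E)\varphi$ on divisors for all $q\nmid N$. Put $\mathcal A_E=\int_{E(\mathbf C)}|\omega_E\wedge\overline{\omega_E}|$ for a N\'eron differential $\omega_E$. We call $\varphi$ \emph{normalized} if the rational number
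\[
\deg(\varphi)\,\mathcal A_E\big/8\pi^2(f,f)_{\Gamma_0(N)}
\]
is a $2$-adic unit. For $X_0(N)$ this number is the square of the Manin constant. Fix a normalized $\varphi$; its existence is checked in Section~\ref{subsec:inputs}.

For $c$ prime to $N$, let $H_c$ be the ring class field of conductor $c$. A compatible system of CM points gives Heegner points $y_c\in E(H_c)$ with
\begin{equation}\label{eq:norm}
\Tr_{H_{cq}/H_c}y_{cq}=
\begin{cases}
\bigl(a_q(E)-\sum_{N\fq=q}\Fr_\fq\bigr)y_c,&q\nmid c,\\
a_q(E)y_c-y_{c/q},&q\mid c,
\end{cases}
\end{equation}
for primes $q\nmid N$; see \cite{PR,CV}.

Let $K_\infty=\bigcup K_j$ be the anticyclotomic $\Z_2$-extension of $K$. Put $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=\Z_2[[\Gamma]]$, and let $\iota$ be the involution of $\Lambda$ that inverts $\Gamma$. Set
\[
\mathfrak S=\varprojlim_j\varprojlim_e\Sel_{2^e}(E/K_j),\qquad
\mathfrak X=\Hom\bigl(\Sel_{2^\infty}(E/K_\infty),\Q_2/\Z_2\bigr).
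\]
Suppose that $E$ has good ordinary reduction at $2$, and let $\lambda$ be the unit root of $x^2-a_2(E)x+2$. The points $\lambda^{-k}(y_{2^k}-\lambda^{-1}y_{2^{k-1}})$, $k\ge1$, are compatible under traces. They define the \emph{Heegner class} $\kappa_\infty\in\mathfrak S$. The case $p=2$ of Perrin-Riou's conjecture reads as follows.

\begin{conjecture}
The $\Lambda$-modules $\mathfrak S$ and $\mathfrak X$ have rank one, and
\begin{equation}\label{eq:MC}
\Char_\Lambda(\mathfrak X_{\rm tors})=
\Char_\Lambda(\mathfrak S/\Lambda\kappa_\infty)\cdot
\Char_\Lambda(\mathfrak S/\Lambda\kappa_\infty)^\iota .
\end{equation}
\end{conjecture}

\subsection{Two low-corank results and the normalization}\label{subsec:inputs}
As in \cite{Sun}, we use the main theorems of the preprints \cite{OAIconverse,OAIbsd}. For an elliptic curve $C/\Q$ whose $2^\infty$-Selmer corank is zero or one, they state:
\begin{description}
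\item[\LC] this corank equals the Mordell--Weil rank and the analytic rank, and $\Sha(C/\Q)$ is finite;
\item[\BSD] the quotient of the two sides of the Birch--Swinnerton-Dyer formula for $C$ is a rational number of $2$-adic valuation zero.
\end{description}
All three theorems below depend on these results, through Proposition~\ref{prop:base} only.

For a ring class character $\chi$ of conductor $c$ prime to $N$, the function $L(E/K,\chi,s)$ has sign $-1$. Put $y_\chi=\sum_{\sigma\in\Gal(H_c/K)}\chi(\sigma)\sigma y_c$. The explicit Gross--Zagier formula \cite[Theorems 1.1 and 1.5]{CST} is
\begin{equation}\label{eq:GZ}
L'(E/K,\chi,1)=\frac{8\pi^2(f,f)_{\Gamma_0(N)}}{c\sqrt{|D|}\,\deg\varphi}\,\widehat h_K(y_\chi),
\end{equation}
where $\widehat h_K$ is the N\'eron--Tate height over $K$. By Cornut and Vatsal \cite[\S1.3 and \S4]{CV}, if $N$ is odd, then $y_\chi\ne0$ for characters $\chi$ of $\Gamma$ of arbitrarily large conductor. In the ordinary case this gives $\kappa_\infty\ne0$.

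Normalized parametrizations exist. Since $V$ is irreducible, any two curves isogenous to $E$ are related by an isogeny of odd degree. For $X_0(N)$ it therefore suffices that the optimal Manin constant be odd. This is known by \cite{Ces} if $4\nmid N$; for the general case see \cite[Proposition 5.1]{Sun}. By \cite[Theorem 1]{RT}, moving two primes $\ell,\ell'$ into the quaternion discriminant divides the optimal degree by $n_\ell n_{\ell'}/\mathcal E^2$, where $n_\ell,n_{\ell'}$ are orders of geometric component groups and $\mathcal E\mid n_\ell n_{\ell'}$. Under \Heeg\ these numbers are odd. Let $\mathrm{pr}:\operatorname{Jac}(X)\to E$ be the optimal quotient followed by an isogeny of odd degree, and choose $\ell_0\nmid2N$ with $a_{\ell_0}(E)$ odd. Then $x\mapsto\mathrm{pr}\bigl((T_{\ell_0}-\ell_0-1)x\bigr)$ is a normalized parametrization.

\subsection{The main conjecture and a converse theorem}
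\begin{theorem}\label{thm:main}
Assume \Sur\ and \Heeg, and suppose that $E$ has good ordinary reduction at $2$. Then $\mathfrak S$ and $\mathfrak X$ have $\Lambda$-rank one, and \eqref{eq:MC} holds in $\Lambda$.
\end{theorem}

The equality includes the $\mu$-invariant. For $N^-=1$ there is no condition on Tamagawa numbers.

For a ring class character $\chi$ of conductor $c$, let $s_2(E,\chi)$ be the multiplicity of $\chi$ in $\Hom(\Sel_{2^\infty}(E/H_c),\Q_2/\Z_2)\otimes\overline\Q_2$. Complex conjugation gives $s_2(E,\chi)=s_2(E,\chi^{-1})$.

\begin{theorem}\label{thm:converse}
Assume \Sur\ and \Heeg. Let $\chi$ be a ring class character of $2$-power order and conductor $c$ prime to $N$, such that $\chi^2$ is unramified at the odd inert primes. If $c$ is even, assume that $E$ has good ordinary reduction at $2$. Then $s_2(E,\chi)\ge1$, and
\[
s_2(E,\chi)=1\quad\Longleftrightarrow\quad y_\chi\ne0\quad\Longleftrightarrow\quad L'(E/K,\chi,1)\ne0 .
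\]
\end{theorem}

\subsection{Ranks of twists over quadratic fields}
Let $F$ be a quadratic field with discriminant $d_F$ prime to $N$. Let $\Xi$ be the set of quadratic characters of $G_F$ unramified at the primes dividing $2Nd_F$, ordered by the norm of the conductor. For $\xi\in\Xi$, let $E^\xi/F$ be the corresponding twist. Almost none of these curves descend to $\Q$.

\begin{theorem}\label{thm:goldfeld}
Assume \Sur\ and $F\ne\Q(\sqrt{\Delta_E})$.
\begin{enumerate}
\item For a positive proportion of $\xi\in\Xi$,
\begin{equation}\label{eq:rankone}
\rank E^\xi(F)=\ord_{s=1}L(E^\xi/F,s)=1,\qquad \#\Sha(E^\xi/F)<\infty .
\end{equation}
\item Suppose that $F$ is imaginary, that $E$ is semistable, and that $\ord_\ell\Delta_E$ is odd for every $\ell\mid N$. Then \eqref{eq:rankone} holds on a subset of $\Xi$ of density $1/2$, and $E^\xi(F)$ is finite on a subset of density $1/2$.
\end{enumerate}
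\end{theorem}

Part (2) is the Mordell--Weil form of Goldfeld's conjecture for the family $\Xi$. It applies, for example, to the curve of conductor $389$ over every imaginary quadratic field in which $389$ is unramified. The rank-zero half follows from Smith's theorem \cite{Smith} and known parity results, and we do not prove that those twists have nonzero central value. The new assertion is the rank-one half.

\subsection{Relation to previous work}
For odd $p$, one divisibility in Perrin-Riou's conjecture is due to Howard \cite{Howard}, following Bertolini \cite{Bertolini}. Equality has been proved under various hypotheses in \cite{Wan,BCK,CGS,BCS}, always with $p$ odd. Recent work at $2$ includes Kolyvagin's method for Kato's Euler system \cite{BT} and Rubin's conjecture on local units \cite{BK}. We know of no earlier proof of \eqref{eq:MC} at $2$. For $\chi^2=1$, Theorem~\ref{thm:converse} already follows from \LC. Goldfeld's conjecture over $\Q$ is proved in \cite{OAIconverse}.

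Several ideas are borrowed. Lemmas~\ref{lem:genus} and \ref{lem:descent} adapt the genus points and the simultaneous descent of \cite{Sun}, which build on \cite{TYZ,MR,KMR}. The use of tame deformations in place of Kolyvagin derivatives, with first-order terms controlled by cochains and commutators and with divisors removed by adding variables, originates in \cite{OAIexact}. It was developed for odd $p$ in the cyclotomic setting by Fan--Wan and Xu; see \cite{Xu}. Ultrafilter limits of Heegner classes appear in \cite{Sweeting}. Passing a main conjecture through a congruence is the method of Greenberg--Vatsal \cite{GV}, and Kriz--Li \cite{KL} used congruences modulo $2$ between Heegner points of twists.

An anticyclotomic deformation ramifies at two conjugate primes, and their contributions to the obstruction cancel on a line. Lemma~\ref{lem:obstruction} shows that this is the only cancellation. It uses no eigenspaces of complex conjugation, so it remains valid in characteristic two. This is what makes the result integral.

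\paragraph{Outline of the proof.}
The Selmer complex of a ring class character is given by a square matrix $M$. Heegner points give a column $x$ and a row $y$ with $Mx=0$ and $yM=0$. Theorems~\ref{thm:main} and \ref{thm:converse} follow from the identity
\[
xy=Q\cdot\adj(M),\qquad Q\text{ a unit},
\]
where $\adj$ is the adjugate matrix. In Section~\ref{sec:tame} we add tame variables until the entries of $\adj(M)$ have no common factor, which forces $Q$ to be integral. In Section~\ref{sec:base} we find a genus character of Selmer corank one, at which \BSD\ shows that $Q$ is a unit. Characters of $2$-power order are residually trivial, and Section~\ref{sec:proofs} uses this congruence to pass from the genus character to the others.

\section{Genus points and auxiliary characters}
\subsection{Heegner points on a twist}
Let $d_0\equiv1\pmod4$ be a squarefree integer prime to $N$, all of whose prime factors are inert in $K$. We allow $d_0=1$. Put
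\[
A=E^{d_0},\qquad T=T_2A,\qquad \nu=\#\{q\mid d_0:\ a_q(E)\text{ is even}\}.
\]
For squarefree $d\equiv1\pmod 4$ prime to $D$, the character $\chi_d$ of $K(\sqrt d)/K$ is a ring class character of conductor $|d|$. We identify the points of $A$ with the $\chi_{d_0}$-isotypic points of $E$.

\begin{lemma}\label{lem:genus}
For $c$ prime to $Nd_0$ there is a unique $P_c\in A(H_c)$ such that
\[
2^\nu P_c=\Bigl(\frac{d_0}{c}\Bigr)\sum_{\sigma\in\Gal(H_{c|d_0|}/H_c)}\chi_{d_0}(\sigma)\,\sigma y_{c|d_0|}.
\]
These points satisfy \eqref{eq:norm} with $A$ in place of $E$.
\end{lemma}
\begin{proof}
The Galois group is a product of cyclic groups of order $q+1$, for $q\mid d_0$, and $\chi_{d_0}$ is nontrivial on each. Let $S_q$ be the sum of the elements of the $q$-factor and $S_q^+$ the sum over its subgroup of squares. The signed sum is $\prod_q(2S_q^+-S_q)$. By \eqref{eq:norm}, $S_q$ removes $q$ from the conductor and multiplies by $a_q(E)$. Every term in the expanded product is therefore divisible by $2^\nu$. There is no $2$-torsion, so the quotient is unique, is $\chi_{d_0}$-isotypic, and inherits the norm relations. The sign $(d_0/c)$ converts these into the relations for $A$, because $a_q(A)=(d_0/q)a_q(E)$ and $\Fr_\fq\sqrt{d_0}=(d_0/q)\sqrt{d_0}$ when $N\fq=q$.
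\end{proof}

If $E$ is good ordinary at $2$, so is $A$. From now on $\lambda$ is the unit root for $A$. For odd $c$ and $k\ge1$, put $P_{c,k}=\lambda^{-k}(P_{2^kc}-\lambda^{-1}P_{2^{k-1}c})$. These points are trace-compatible in $k$. The degree $[H_{2c}:H_c]$ is $1,3,2$ according as $2$ is split, inert or ramified, and in each case \eqref{eq:norm} gives
\begin{equation}\label{eq:euler2}
\Tr_{H_{2c}/H_c}P_{c,1}=\prod_{v\mid2}\bigl(1-\lambda^{-f_v}\Fr_v\bigr)P_c,
\end{equation}
where $f_v$ is the residue degree.

\subsection{Auxiliary pairs}
\begin{definition*}
An \emph{auxiliary pair of depth $n$} consists of a prime $q\nmid2N$ that splits in $K$ and has $a_q(E)$ odd, together with a homomorphism $\psi:\Gal(H_q/K)\to\Z/2^n$.
\end{definition*}
Thus Frobenius at $q$ has order three on $V$, and $\RG(K_\fq,V)=0$ for $\fq\mid q$. Let $h$ be the class number of $K$. For an ideal $\fa$ with $\fa^h=(a)$, put $u_\fa=a/\bar a$. This is well defined because $\cO_K^\times=\{\pm1\}$.

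\begin{lemma}\label{lem:aux}
\begin{enumerate}
\item Let $v$ be a split prime of $K$. There is $j$ such that for each $n\ge j$ there are infinitely many auxiliary pairs of depth $n$ for which $\psi(\Fr_v)\not\equiv0\pmod{2^j}$ and $\psi$ takes the value $h$ on an inertia group above $q$.
\item Let $\Sigma'$ be a finite set of primes generating the class group. Put $n'=n+v_2(h)$ and $J=K(\mu_{2^{n'}},u_v^{1/2^{n'}}:v\in\Sigma')$. Let $q\nmid2N$ be prime to $\Sigma'$, split completely in $J$, and have $a_q(E)$ odd. Then there is an auxiliary pair $(q,\psi)$ of depth $n$ such that $\psi$ is trivial on the decomposition groups at $\Sigma'$ and surjective on the inertia groups above $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $q=\fq\bar\fq\equiv1\pmod{2^n}$, choose a surjection $\log:(\cO_K/\fq)^\times\to\Z/2^n$. Then $\fa\mapsto\log u_\fa$ is a character of $\Gal(H_q/K)$. It maps $\Gal(H_q/H_1)$, which is the inertia group at both primes above $q$, onto $h\cdot\Z/2^n$.

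For (1), the element $u_v$ has infinite order. By Kummer theory it is not a $2^j$th power in $K(V,\mu_{2^\infty})$ for some $j$. Hence some element of $G_{K(\mu_{2^\infty})}$ has order three on $V$ and moves $u_v^{1/2^j}$. Apply Chebotarev's theorem.

For (2), form the character at depth $n'$. It kills the primes of $\Sigma'$. These generate the class group, so its image is the image of inertia, namely $h\cdot\Z/2^{n'}\simeq\Z/2^n$.
\end{proof}

\section{Selmer complexes and Heegner vectors}
We treat two cases together. In the \emph{unramified case}, the reduction at $2$ is arbitrary. In the \emph{ordinary case}, $E$ is good ordinary at $2$. Let $\cO$ be the ring of integers of a finite extension of $\Q_2$, with maximal ideal $\mathfrak p$.

\begin{definition*}
A ring class character $\chi:G_K\to\cO^\times$ of $2$-power order is \emph{admissible} if its conductor is $2^kc$, where $c$ is a product of distinct odd split primes not dividing $N$, and where $k=0$ in the unramified case.
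\end{definition*}
In the unramified case put $R=\cO$ and $\alpha=\chi$. In the ordinary case put $R=\cO[[\Gamma]]$, and let $\alpha$ be the product of $\chi$ with the tautological character. Given $r\ge0$ auxiliary pairs $(q_i,\psi_i)$ of depth $n$, with distinct primes $q_i\nmid c$, put
\begin{equation}\label{eq:Rn}
R_n=R[[t_1,\dots,t_r]]/\bigl((1+t_i)^{2^n}-1\bigr)_i,\qquad
\alpha_n=\alpha\prod_i(1+t_i)^{\psi_i}.
\end{equation}
Below, $B$ is a quotient of $R_n$ or a local $R_n$-algebra of finite cardinality, and $\beta:G_K\to B^\times$ is the image of $\alpha_n$.

\subsection{The local conditions}
Let $L/K$ be the pro-$2$ extension cut out by $\alpha_n$, with group $G$. Let $\Sigma$ be a finite set of primes of $K$ containing those dividing $2Nd_0c\prod q_i$. For $v\in\Sigma$ define $U_v\to\RG(K_v,T\otimes\beta)$ as follows.
\begin{enumerate}
\item[(a)] For $v\mid2$ in the ordinary case, $U_v=\RG(K_v,T^+\otimes\beta)$, where $T^+$ is the Tate module of the formal group. Put $T^-=T/T^+$, and write $\lambda(g)$ for the action of $g\in G_{K_v}$ on it.
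\item[(b)] For $v\mid c\prod q_i$, take $U_v=0$.
\item[(c)] Any other $v$ is unramified in $L$. Let $Y_v$ be the $2$-adic completion of $A(L\otimes K_v)$. If $v\mid N^+$, let $Y_v^0\subset Y_v$ be the subgroup with reduction in the identity components; otherwise put $Y_v^0=Y_v$. For infinite $L$, take inverse limits under traces. Put $U_v=Y_v^0[-1]\otimes^{\mathbf L}_{\Z_2[[G]]}B$, with the morphism given by the Kummer map.
\end{enumerate}
In (c) the Kummer map determines a unique morphism $Y^0_v[-1]\to\RG(L\otimes K_v,T)$, since the target has no $H^0$. At each finite level $Y_v^0$ is cohomologically trivial. For $v\mid N^-d_0$ this holds because $v$ splits completely in $L$, and otherwise it follows from Lang's theorem. Hence $Y_v^0$ has projective dimension at most one, and its formation commutes with derived coinvariants. In particular $U_v$ depends only on $\beta|_{G_{K_v}}$. At a good odd prime, (c) is the unramified condition, so $\Sigma$ may be enlarged freely.

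Let $C(\beta)$ be the Selmer complex of these conditions \cite{NekSC}. Put
\[
Z_v=\operatorname{cone}\bigl(U_v\to\RG(K_v,T\otimes\beta)\bigr),\qquad Z_v^*=\RHom_B(U_v,B)[-2].
\]
There are exact triangles
\begin{equation}\label{eq:triangles}
C(\beta)\to\RG(G_{K,\Sigma},T\otimes\beta)\to\bigoplus Z_v,\qquad
\RG_c(G_{K,\Sigma},T\otimes\beta)\to C(\beta)\to\bigoplus U_v,
\end{equation}
and both commute with change of $B$. As $K$ has no real place, perfectness and Poitou--Tate duality hold at $p=2$ in their usual form.

To control local invariants, let $n_v$ be the order of the geometric component group of $A$ at $v$, and put
\[
\fa_v=\bigl(2n_v,\ \beta(\Fr_v)^6-1\bigr)\quad(v\mid N^+c),\qquad
\fa_v^\pm=\bigl(\lambda(g)\beta(g)^{\pm1}-1:\ g\in G_{K_v}\bigr)\quad(v\mid2).
\]
Here $\Fr_v$ is a fixed lift of Frobenius. Let $\fe(\beta)=\prod\fa_v^2\cdot\prod\fa_v^+\fa_v^-$, where the second product occurs only in the ordinary case.

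\begin{lemma}\label{lem:complex}
The complex $C(\beta)$ is represented by $B^m\xrightarrow{M}B^m$ in degrees $1,2$, with entries in the maximal ideal. The integer $m$ does not depend on the auxiliary pairs. There are exact sequences
\begin{align*}
\bigoplus H^0(Z_v)&\to\ker M\to H^1(G_{K,\Sigma},T\otimes\beta)\to\bigoplus H^1(Z_v),\\
\bigoplus H^0(Z_v^*)&\to\ker M^t\to H^1(G_{K,\Sigma},T\otimes\beta^{-1})\to\bigoplus H^1(Z_v^*),
\end{align*}
whose left-hand terms are killed by $\fe(\beta)$.
\end{lemma}
\begin{proof}
The complex is perfect, so its amplitude can be computed over the residue field. There each map $H^0(U_v)\to H^0(K_v,V)$ is injective, and $V^{G_K}=0$. The first triangle in \eqref{eq:triangles} gives $H^i=0$ for $i\le0$. The second gives $H^i=0$ for $i\ge3$, since $H^3_c$ is dual to $V^{G_K}$. The Euler characteristics of $\RG_c$ and $\bigoplus U_v$ are $2$ and $-2$, so the two ranks agree. The auxiliary primes do not change the residual complex, as all their residual local terms vanish. The exact sequences come from the first triangle and from the dual of the second.

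In case (a) the two groups $H^0$ are $H^0(K_v,T^-\otimes\beta^{\pm1})$, which are killed by $\fa_v^\pm$. In cases (b) and (c) we have $H^0(Z_v^*)=0$. For $v\mid q_i$, also $Z_v=0$. For $v\mid c$, some inertia element acts by the image of a nontrivial $2$-power root of unity, so $H^0(Z_v)=H^0(K_v,T\otimes\beta)$ is killed by $2$. On the $2$-torsion of $T\otimes\beta$, the element $\Fr_v^6$ acts by $\beta(\Fr_v)^6$. Thus $\fa_v$ kills $H^0(Z_v)$.

In case (c) we may assume that $L/K$ is finite. Local Tate duality gives a triangle
\[
Y_v[-1]\to\RG(L\otimes K_v,T)\to\RHom(Y_v,\Z_2)[-1].
\]
Put $\Phi=Y_v/Y_v^0$. Over $\Z_2[G]$, the complex $Z_v$ is then an iterated extension of $\Phi[-1]$, $\RHom(\Phi,\Z_2)[-1]$ and $\RHom(Y_v^0,\Z_2)[-1]$. The last is a complex of free modules in degrees $1,2$, and has no $H^0$ after any base change. The first two vanish unless $v\mid N^+$, and are then killed by $n_v$ and $\Fr_v^6-1$. Hence $\fa_v^2$ kills $H^0(Z_v)$.
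\end{proof}

We call the images of $\ker M$ and $\ker M^t$ the \emph{Selmer classes} and the \emph{dual Selmer classes}. At each $v\in\Sigma$, a dual Selmer class is orthogonal to the image of $H^1(U_v)$.

\subsection{The Heegner vectors}
Put $c'=c\prod q_i$. In the unramified case take the point $P_{c'}$, and in the ordinary case the system $(P_{c',k})_k$. The Kummer map and Shapiro's lemma give classes $\kappa^\pm\in H^1(G_{K,\Sigma},T\otimes\alpha_n^{\pm1})$.

\begin{lemma}\label{lem:vectors}
For $B=R_n$, the classes $\kappa^+$ and $\kappa^-$ lift uniquely to a column $x$ and a row $y$ with $Mx=0$ and $yM=0$.
\end{lemma}
\begin{proof}
Since $\lambda$ is not a root of unity, $\fe(\alpha_n)$ contains a non-zero-divisor. This gives uniqueness. For existence, we show that the images in $H^1(Z_v)$ and $H^1(Z_v^*)$ vanish.

In case (a), the tower $H_{2^kc'}$ is eventually totally ramified at $v$. By trace compatibility, the reduction of $P_{c',k}$ is infinitely divisible in a finite $2$-group, so it is zero. The classes therefore come from $T^+$.

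For $v\mid c$, let $I$ be the inertia group at $v$ of the relevant ring class extension. The $2$-adic completion of the group of local points does not change in a totally ramified extension. The localization of the class with group-ring coefficients thus comes from the ideal generated by $\sum_{\sigma\in I}\sigma$, and $\alpha_n^{\pm1}$ kills this ideal. For $v\mid q_i$ the local cohomology is zero.

In case (c), the condition on $\kappa^-$ is the isotropy of the Kummer image. The condition on $\kappa^+$ needs proof only for $v\mid N^+$. Let $P$ be the trace of our point to a finite subextension $L_0$ of $L$. Take a new pair $(q,\psi)$ of large depth from Lemma~\ref{lem:aux}(1), and let $L_1$ be the compositum of $L_0$ with the field of $\psi$. By \eqref{eq:norm}, $(a_q(A)-\Fr_\fq-\Fr_{\bar\fq})P$ is a trace from $L_1$. The multiplier is a unit of $\Z_2[\Gal(L_0/K)]$. The residue degree of $L_1/L_0$ at $v$ is an arbitrarily large power of $2$, so the trace kills the $2$-part of the component group. Hence $P$ lies in $Y_v^0$.
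\end{proof}

By \eqref{eq:norm} and uniqueness, setting $t_i=0$ recovers the triple $(M,x,y)$ formed without the pair $(q_i,\psi_i)$, up to changes of bases and multiplication of $x,y$ by units. The following is our main technical result. It is proved in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:identity}
Let $\chi$ be admissible, and let $(M,x,y)$ be the triple over $R$ attached to $\alpha$, with no auxiliary pairs. Then $xy=u\cdot\adj(M)$ for some $u\in R^\times$, and $\det M=0$.
\end{theorem}

\subsection{The ratio}
Let $B$ be any local domain, and let $C=[B^m\xrightarrow MB^m]$ be a complex in degrees $1,2$ such that $M$ has corank one over the fraction field. If $Mx=0$ and $yM=0$, then
\[
xy=Q(C,x,y)\adj(M)
\]
for a unique scalar in the fraction field, which we call the \emph{ratio}. Changing bases or adding an identity block multiplies it by a unit of $B$.

\begin{lemma}\label{lem:ratio}
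Let $C'$ be the fibre of a morphism from $C$ to a complex $B^s\xrightarrow{P}B^s$ in degrees $0,1$, with $\det P\ne0$. Over the fraction field, $C'$ and $C$ have the same cohomology. Under this identification, $Q(C',x,y)=Q(C,x,y)/\det P$ up to a unit.
\end{lemma}
\begin{proof}
The matrix of $C'$ is $\left(\begin{smallmatrix}M&0\\ *&-P\end{smallmatrix}\right)$, and the two vectors become $\binom x*$ and $(y,0)$. The upper left block of its adjugate is $\pm\det P\cdot\adj(M)$.
\end{proof}

\section{Tame deformations}\label{sec:tame}
\subsection{The obstruction to lifting a Selmer class}
Let $B$ be finite, with $2^nB=0$. Put $W=T\otimes\beta$ and $W'=T\otimes\beta^{-1}$, with the Weil pairing $\langle\ ,\ \rangle:W\times W'\to B(1)$. Let $\Omega$ be the compositum of $K(A[2^{n+v_2(h)}])$ with the field cut out by $\beta$. It is Galois over $\Q$.

Let $\tau$ be a complex conjugation, and write $g^\tau=\tau g\tau$. A cocycle $z$ with values in $W$ restricts to an equivariant homomorphism on $G_\Omega$. Since $\beta(g^\tau)=\beta(g)^{-1}$, the formula $z^\tau(g)=\tau z(g^\tau)$, with $\tau$ acting on $T$, defines an equivariant homomorphism $G_\Omega\to W'$. The same applies with $W$ and $W'$ exchanged.

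A new auxiliary pair $(q,\psi)$ of depth $n$ gives the character $\beta(1+\varepsilon\psi)$ with values in $B[\varepsilon]/(\varepsilon^2)$. We say that $z$ \emph{lifts along} $(q,\psi)$ if it is the reduction of a Selmer class for this character.

\begin{lemma}\label{lem:obstruction}
Let $z$ be a Selmer class that lifts along all but finitely many auxiliary pairs of depth $n$, and let $b$ be a dual Selmer class. Let $s\in G_K$ act trivially on $T$, and put $\theta=\beta(s)-\beta(s)^{-1}$. Then
\begin{equation}\label{eq:tensor}
\theta^2\,z(g_1)\otimes b(g_2)=\theta^2\,b^\tau(g_1)\otimes z^\tau(g_2)\quad\text{in }W\otimes_BW'\qquad(g_1,g_2\in G_\Omega).
\end{equation}
\end{lemma}
\begin{proof}
Fix cocycles representing $z$ and $b$. Their cup product is everywhere locally trivial, and $B(1)$ is a direct sum of groups $\mu_{2^j}$. Hence $z\cup b=d\gamma$ for a continuous cochain $\gamma:G_K\to B(1)$. Choose a finite Galois extension of $\Q$ containing $\Omega$ through which $z,b,\gamma$ factor. Let $\Sigma'\supset\Sigma$ contain the primes that ramify in it and generate the class group. Let $J$ be the field of Lemma~\ref{lem:aux}(2).

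If $\sigma\in G_K$ has order three on $V$, then $\sigma-1$ is invertible on $W$. Put
\[
\Psi(\sigma)=\bigl\langle(\sigma-1)^{-1}z(\sigma),b(\sigma)\bigr\rangle-\gamma(\sigma).
\]
As $J/K$ is a $2$-extension, $G_J$ contains such elements.

\emph{Reciprocity.} We claim that
\begin{equation}\label{eq:reciprocity}
\Psi(\sigma)+\Psi(\sigma^\tau)=0\qquad\text{for every }\sigma\in G_J\text{ of order three on }V.
\end{equation}
By Chebotarev's theorem, choose a large split prime $q=\fq\bar\fq$ whose Frobenius elements in the fields just chosen are $\sigma$ and $\sigma^\tau$. Take $\psi$ from Lemma~\ref{lem:aux}(2). By hypothesis there is a cocycle $z+\varepsilon z'$ representing a Selmer class for $\beta(1+\varepsilon\psi)$. The cocycle condition is $dz'=-\psi\cup z$. Therefore
\[
\Theta=z'\cup b-\psi\cup\gamma
\]
is a $2$-cocycle with values in $B(1)$, and its local invariants have sum zero.

Outside $\Sigma'\cup\{\fq,\bar\fq\}$ all the cochains are unramified, so the invariant vanishes. At $v\in\Sigma'$ the character $\psi$ is trivial, and the deformed local condition is $U_v\oplus\varepsilon U_v$. Thus $z'$ is a local cocycle whose class comes from $H^1(U_v)$. It is orthogonal to $b$, and the invariant vanishes again.

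At $w\mid q$ the local cohomology of $W$ and $W'$ is zero. We have $z=da_w$ locally, with $a_w=(\Fr_w-1)^{-1}z(\Fr_w)$. Then $z'-\psi\cup a_w$ is a local cocycle, hence a coboundary. So $\Theta$ is locally cohomologous to $\psi\cup(a_w\cup b-\gamma)$. The second factor is an unramified homomorphism with value $\Psi(\Fr_w)$ at Frobenius. Trivialize $B(1)$ by a primitive $2^n$th root of unity $\zeta$. Let $i_w$ be an inertia element that multiplies a $2^n$th root of a uniformizer by $\zeta$. Up to a universal sign, the invariant at $w$ is $\psi(i_w)\Psi(\Fr_w)$. We may take $i_{\bar\fq}=(i_\fq^{-1})^\tau$. Since $\psi$ is anticyclotomic, $\psi(i_{\bar\fq})=\psi(i_\fq)$, and this value is a unit. This proves \eqref{eq:reciprocity}.

\emph{Commutators.} Let $g=g_1g_2g_1^{-1}g_2^{-1}$ with $g_1,g_2\in G_\Omega$. Then $z$ and $b$ vanish at $g$ and at $g^\tau$. Also $g\in G_J$, because $J\Omega/\Omega$ is abelian. The equation $d\gamma=z\cup b$ gives
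\[
\Psi(\sigma g)=\Psi(\sigma)-\gamma(g),\qquad
\gamma(g)=\langle z(g_2),b(g_1)\rangle-\langle z(g_1),b(g_2)\rangle,
\]
and likewise for the conjugates by $\tau$. Applying \eqref{eq:reciprocity} to $\sigma$ and $\sigma g$ yields $\gamma(g)+\gamma(g^\tau)=0$. The Weil pairing is alternating and $\tau$ has determinant $-1$, so
$\langle z(g_1^\tau),b(g_2^\tau)\rangle=\langle b^\tau(g_2),z^\tau(g_1)\rangle$.
It follows that
\[
H(g_1,g_2)=\langle z(g_1),b(g_2)\rangle-\langle b^\tau(g_1),z^\tau(g_2)\rangle
\]
is symmetric in $g_1$ and $g_2$.

\emph{Separation of $W$ and $W'$.} Let $\mathcal N\subset W^2\oplus W'^2$ be the $B$-span of the image of $G_\Omega$ under $(z,b^\tau,b,z^\tau)$. The formula for $H$ defines a $B$-bilinear form on $W^2\oplus W'^2$, which is symmetric on $\mathcal N$. It depends only on the $W^2$-component of its first argument and the $W'^2$-component of its second.

The module $\mathcal N$ is stable under $B[G_K]$. By \Sur\ and Nakayama's lemma, $B[G_K]$ maps onto $\End_B(W)$ and onto $\End_B(W')$. On $(W,W')$, the element $s-\beta(s)^{-1}$ acts as $(\theta,0)$, and $\beta(s)-s$ acts as $(0,\theta)$. Hence $\mathcal N$ is stable under $(\theta S,0)$ and $(0,\theta S')$ for all endomorphisms $S$ of $W$ and $S'$ of $W'$. Apply these operators to the vectors of $g_1$ and $g_2$, respectively. One of the two values of $H$ on the resulting pair is zero, so the other is zero as well:
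\[
\theta^2\bigl(\langle Sz(g_1),S'b(g_2)\rangle-\langle Sb^\tau(g_1),S'z^\tau(g_2)\rangle\bigr)=0.
\]
As $S$ and $S'$ are arbitrary, this is \eqref{eq:tensor}.
\end{proof}

\subsection{Generic families}
Fix a nonprincipal ultrafilter on the positive integers; ``almost all $n$'' and limits in compact sets refer to it. A \emph{family} of length $r$ is a choice, for every $n$, of $r$ auxiliary pairs of depth $n$ with distinct primes. These primes are required to avoid the conductors of the finitely many characters under discussion. An \emph{extension} of a family is obtained by appending further pairs.

Put $R_\infty=R[[t_1,\dots,t_r]]$, a compact regular local ring. Let $(M_n,x_n,y_n)$ be the triple over $R_n$. The kernels of the maps $R_\infty\to R_n$ tend to zero, so these triples have a limit $(M_\infty,x_\infty,y_\infty)$, with $M_\infty x_\infty=0$ and $y_\infty M_\infty=0$. Over any $R_\infty$-algebra of finite cardinality it agrees with $(M_n,x_n,y_n)$ for almost all $n$. Limits of invertible matrices are invertible. Hence setting some $t_i$ to zero gives the triple of the shorter family, up to changes of bases and unit multiples of the vectors.

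A family is \emph{prepared} for $\chi$ if $r\ge2$, if $\psi_1$ and $\psi_2$ take the value $h$ on inertia for almost all $n$, and if for each $v\mid N^+c$ some limit $\lim_n\psi_i(\Fr_v)\in\Z_2$ is nonzero. Prepared families exist by Lemma~\ref{lem:aux}(1).

For fixed $v$ the restrictions $\alpha_n|_{G_{K_v}}$ converge. Let $\fe_\infty\subset R_\infty$ be the ideal defined from these limits by the formula for $\fe(\beta)$. For a prepared family,
\begin{equation}\label{eq:height}
\fe_\infty\text{ lies in no prime of height at most one.}
\end{equation}
Indeed, $\fa_v$ contains a power of $2$ and an element that is nonzero modulo $\mathfrak p$. For $v\mid2$, the prime $v$ ramifies in $K_\infty$. A prime of height at most one containing $\fa_v^\pm$ would therefore be the kernel of a specialization of $\Gamma$ at a character of finite order. Under that specialization the generator given by Frobenius has nonzero constant term, because $\lambda$ is not a root of unity.

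\begin{definition*}
A family is \emph{generic} for $\chi$ if $\det M_\infty\ne0$ or the entries of $\adj(M_\infty)$ have greatest common divisor $1$.
\end{definition*}
Setting the new variables to zero shows that an extension of a generic family is generic.

\begin{proposition}\label{prop:generic}
Every family prepared for $\chi$ has an extension that is generic for $\chi$.
\end{proposition}
\begin{proof}
For an extension of the family, let $\rho$ be the corank of $M_\infty$ over the fraction field, and let $\delta$ be the greatest common divisor of its minors of size $m-\rho$. Let $\ord\delta$ be its order at the maximal ideal. Replace the family by an extension for which $(\rho,\ord\delta)$ is lexicographically least. Suppose that it is not generic. Then $\rho\ge1$, and either $\rho\ge2$ or $\delta$ is a nonunit. Let $\mathfrak P$ be a height-one prime containing $\delta$ if $\delta$ is a nonunit, and put $\mathfrak P=0$ otherwise.

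\emph{A vector that always lifts.} Choose a minor of size $m-\rho$ whose quotient by $\delta$ is not in $\mathfrak P$, and adjoin one more column to its submatrix. The signed maximal minors of the enlarged submatrix, divided by $\delta$ and completed by zeros, form a vector $w\in R_\infty^m$. It is nonzero modulo $\mathfrak P$. All minors of size $m-\rho+1$ vanish, so $M_\infty w=0$.

Consider any extension by one variable $t'$. Choose bases at each level so that its matrix $M'_\infty$ specializes to $M_\infty$ at $t'=0$. Its corank is at most $\rho$, hence equal to $\rho$. The specialization $\delta'(0)$ divides $\delta$, and by minimality
\[
\ord\delta'\le\ord\delta'(0)\le\ord\delta\le\ord\delta'.
\]
We may therefore assume that $\delta'(0)=\delta$. The same minors of $M'_\infty$, divided by $\delta'$, then give a lift of $w$ to $\ker M'_\infty$.

\emph{A specialization.} The elements $(1+t_1)^{2h}-1$ and $(1+t_2)^{2h}-1$ are coprime, so we may assume that the first is not in $\mathfrak P$. Multiply it by an element of $\fe_\infty\setminus\mathfrak P$, which exists by \eqref{eq:height}, and by a coordinate of $w$ outside $\mathfrak P$. Some prime of coheight one contains $\mathfrak P$ and avoids this product. Normalizing its quotient gives a local homomorphism $R_\infty\to\cO'$, where $\cO'$ is a complete discrete valuation ring with finite residue field. It may have characteristic zero or two. Over $\cO'$ the matrix $M_\infty$ has corank at least two.

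Let $\varpi$ be a uniformizer of $\cO'$, and let $\theta\ne0$ be the image of $(1+t_1)^h-(1+t_1)^{-h}$. Choose $j$ such that $\varpi^j$ lies in $\theta\fe_\infty\cO'$ and is divisible by some coordinate of $w$. Put $B=\cO'/\varpi^{5j+1}$.

For almost all $n$, the ring $B$ is an $R_n$-algebra killed by $2^n$, the matrices $M_n$ and $M_\infty$ have the same image $M$ over $B$, and $\fe(\beta)=\fe_\infty B$. Let $s$ be an inertia element above $q_1$ with $\psi_1(s)=h$. It acts trivially on $T$, and $\beta(s)-\beta(s)^{-1}=\theta$. It is central in $\Gal(\Omega/K)$, so $\theta$ kills $H^1(\Gal(\Omega/K),W\oplus W')$. By Lemma~\ref{lem:complex}, the kernels of
\begin{equation}\label{eq:restrict}
\ker M\to\Hom(G_\Omega,W),\qquad \ker M^t\to\Hom(G_\Omega,W')
\end{equation}
are killed by $\varpi^j$.

\emph{The contradiction.} Let $z$ be the Selmer class of $w$. If all values of $z$ on $G_\Omega$ were divisible by $\varpi^{2j+1}$, then $\varpi^{3j}w$ would lie in the first kernel, and $\varpi^{4j}w=0$ in $B^m$. This is false. Hence some coordinate of some $z(g_1)$ divides $\varpi^{2j}$.

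Suppose that $z$ satisfies the hypothesis of Lemma~\ref{lem:obstruction}. Taking that coordinate in \eqref{eq:tensor} gives $\varpi^{4j}b|_{G_\Omega}\in Bz^\tau$ for every dual Selmer class $b$. Now $\ker M^t$ contains a copy of $B^2$. The image of $\varpi^{4j}B^2$ under \eqref{eq:restrict} is then cyclic. This image maps onto $\varpi^{5j}B^2$, which is not cyclic.

So for almost all $n$ there are infinitely many auxiliary pairs of depth $n$ along which $z$ does not lift. Append one of them at each such $n$, and any pair at the other $n$. We have shown that $w$ lifts to $\ker M'_\infty$. Sending $t'$ to $\varepsilon$ lifts $z$ along the appended pair for almost all $n$, a contradiction.
\end{proof}

\section{Simultaneous descent and the index formula}\label{sec:base}
\subsection{A terminal twist with split support}
The descent in \cite[\S3]{Sun} uses inert primes. We need split primes, whose Euler factors survive modulo $2$ in a family. As no condition on $E[4]$ is imposed, the exceptional class of that paper does not arise.

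\begin{lemma}\label{lem:descent}
There is a product $d_1$ of distinct split primes not dividing $2N$, which is a square at all places dividing $2NDd_0\infty$, such that the $2$-Selmer groups of $A^{d_1}$ and $A^{d_1D}$ over $\Q$ have dimensions $0$ and $1$ in some order.
\end{lemma}
\begin{proof}
Let $\Omega_1=K(V,\mu_8,\sqrt\ell:\ell\mid NDd_0)$, and fix an element of $\Gal(\Omega_1/K)$ of order two on $V$. Let $\mathcal P$ be the set of primes $q\nmid 2NDd_0$ with Frobenius conjugate to it. They split in $K$. By quadratic reciprocity, the product of an even number of them is a square at all places dividing $2NDd_0\infty$.

For $q\in\mathcal P$, the group $H^1(\Q_q,V)$ is a plane over $\F_2$. It carries a nondegenerate quadratic form for which the Kummer images of all quadratic twists are isotropic \cite[\S5]{KMR}. Such a plane has at most two isotropic lines. One is the unramified line. The other is the Kummer image of both ramified twists \cite[Lemma 2.11]{MR}. Replacing the first by the second lowers the dimension of a Selmer group by one if its localization at $q$ is nonzero, and raises it by one otherwise. This follows from Poitou--Tate duality and \cite[Theorem 3.9]{KMR}, as in \cite[Lemma 3.6]{Sun}.

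The group $\Gal(\Omega_1/\Q)$ has a normal subgroup of order three with no fixed vector in $V$. Hence $H^1(\Q,V)$ injects into $\Hom(G_{\Omega_1},V)$. Since $V$ is absolutely irreducible, $t$ independent classes map $G_{\Omega_1}$ onto $V^t$. By Chebotarev's theorem, every linear form on a finite subspace of $H^1(\Q,V)$ is the localization at infinitely many $q\in\mathcal P$. Given two finite subspaces, one prime can thus have nonzero localization on each of them that is nonzero.

Start with the $2$-Selmer groups of $A$ and $A^D$. The root numbers are opposite and there is no rational $2$-torsion, so the sum of the dimensions is odd \cite{Monsky}. Switching lines in both groups at a new prime realizes the moves
\[
(a,b)\mapsto(a-1,b-1),\qquad(0,b)\mapsto(1,b-1),\qquad(a,0)\mapsto(a-1,1)\qquad(a,b\ge1).
\]
The larger dimension falls at each step until the pair is $\{0,1\}$. One more step preserves this pair, so we may use an even number of primes. Let $d_1$ be their product. Twisting by $d_1$ switches the lines at these primes and changes no other local condition \cite[Lemma 2.10]{MR}.
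\end{proof}

\subsection{The ratio at the terminal twist}
The character $\chi_{d_1}$ is admissible, with $\cO=\Z_2$. Let $(C,x,y)$ be its complex and vectors over $\Z_2$, with no auxiliary pairs. In the ordinary case we specialize at the trivial character of $\Gamma$.

\begin{proposition}\label{prop:base}
The complex $C$ has corank one, and $Q(C,x,y)\in\Z_2^\times$.
\end{proposition}
\begin{proof}
Put $d=d_0d_1$ and $A'=E^d$. By Lemma~\ref{lem:descent} and the Cassels--Tate pairing, the $2^\infty$-Selmer coranks of $E^d$ and $E^{dD}$ are $0$ and $1$. By \LC, the curve $A'/K$ has analytic and algebraic rank one and finite $\Sha$. Its Weil restriction is isogenous to $E^d\times E^{dD}$. The Birch--Swinnerton-Dyer quotient is invariant under Weil restriction and isogeny \cite{MilneWeil}, \cite[I.7.3]{Milne}. So \BSD\ gives, up to a rational $2$-adic unit,
\[
L'(A'/K,1)=\frac{\mathcal A_{A'}}{\sqrt{|D|}}\;\widehat h_K(P_0)\;\#\Sha(A'/K)\prod_vc_v(A'/K),
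\]
where $P_0$ generates $A'(K)$ modulo its torsion, which has odd order; cf.\ \cite[V.2]{GZ}. Here $\mathcal A_{A'}=\mathcal A_E/|d|$, and a minimal differential stays minimal over $K$ because $(D,Nd)=1$.

Let $P=\sum_{\sigma\in\Gal(H_{d_1}/K)}\chi_{d_1}(\sigma)\sigma P_{d_1}\in A'(K)$, so that $2^\nu P=\pm y_{\chi_d}$. For $v\mid N^-$ the number $c_v$ is odd. For $v\mid d$ the reduction has type $I_0^*$ and $c_v=\#V^{\Fr_v}$. At an inert $q\mid d_0$ this is $4$ or $1$ according as $a_q(E)$ is even or odd. The inert primes therefore contribute $4^\nu$ to the $2$-part of the Tamagawa product. As $\varphi$ is normalized, comparison with \eqref{eq:GZ} gives
\begin{equation}\label{eq:index}
2v_2\bigl([A'(K):\Z P]\bigr)-v_2\bigl(\#\Sha(A'/K)\bigr)=\sum_{v\mid N^+d_1}v_2(c_v).
\end{equation}

Let $C^{\rm Kum}$ be the Selmer complex of $T_2A'$ with the Kummer condition at every prime. Its $H^1$ is $A'(K)\otimes\Z_2$, and its $H^2$ is the dual of $\Sel_{2^\infty}(A'/K)$. It has corank one, and the entries of its adjugate matrix generate the ideal $(\#\Sha(A'/K))$. So the left side of \eqref{eq:index} is $v_2(Q(C^{\rm Kum},P,P))$.

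We pass to $C$ by Lemma~\ref{lem:ratio}, which applies over $\Z_2$ to any finite group placed in degree one. At $v\mid N^+d_1$, the Kummer condition is replaced by a subgroup whose index is the $2$-part of $c_v$. By \eqref{eq:index} the ratio becomes a unit. This settles the unramified case.

In the ordinary case, let $e_v$ be the order of the $2$-part of the group of points of $A'$ over the residue field at $v\mid2$. The group $H^1(K_v,T^+)$ is the group of points of the formal group, which has index $e_v$ in the Kummer image. By local duality $H^2(K_v,T^+)$ has order $e_v$. Thus the ordinary condition divides the ratio by $e_v^2$. On the other hand, \eqref{eq:euler2} shows that $x$ and $y$ are both $\prod_{v\mid2}(1-\lambda^{-f_v})P$, and $1-\lambda^{-f_v}$ has the same valuation as $e_v$. The two changes cancel.
\end{proof}

\section{Congruences and the main conjecture}\label{sec:proofs}
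\subsection{Proof of the matrix identity}
Fix a family prepared for $\chi$, and let a bar denote reduction to the domain $R_\infty/\mathfrak p$. Call $\chi$ \emph{primitive} for the family if $\overline M_\infty$ has corank one and the ratio of $(\overline M_\infty,\bar x_\infty,\bar y_\infty)$ is a unit.

\begin{lemma}\label{lem:congruence}
The character $\chi$ is primitive if and only if the trivial character is.
\end{lemma}
\begin{proof}
Modulo $\mathfrak p$ both give the same character $\bar\alpha_n$. The local conditions differ only at $v\mid c$, where they are zero for $\chi$ and unramified for the trivial character. Hence the complex for $\chi$ is the fibre of a morphism from the complex for $1$ to
\[
\bigoplus_{v\mid c}\bigl[V\otimes\bar\alpha_n\xrightarrow{\ \Fr_v-1\ }V\otimes\bar\alpha_n\bigr].
\]
The matrices of these morphisms converge, so the same holds in the limit. For $q=\fq\bar\fq$ dividing $c$, put
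\[
\eta_q=\lim_n\bar\alpha_n(\Fr_\fq),\qquad \mathcal E=\prod_{q\mid c}\bigl(a_q(A)+\eta_q+\eta_q^{-1}\bigr).
\]
The family is prepared, so each $\eta_q$ is a nonconstant power series and $\mathcal E\ne0$. The determinant of $\Fr_\fq-1$ is $\eta_q^2+a_q(A)\eta_q+1$, and at $\bar\fq$ it is the same expression in $\eta_q^{-1}$. The total determinant is thus $\mathcal E^2$. In particular the two coranks agree.

By the norm relations, the global classes $\bar\kappa^\pm$ for $\chi$ are the corresponding classes for $1$ multiplied by the level-$n$ version of $\mathcal E$. By Lemma~\ref{lem:complex}, the same relations hold for the vectors up to errors killed by $\fe(\bar\alpha_n)$. In the limit these errors are killed by $\fe_\infty$, which is nonzero modulo $\mathfrak p$ by \eqref{eq:height}. They lie in free modules, so they vanish. By Lemma~\ref{lem:ratio}, passing from $1$ to $\chi$ multiplies the ratio by $\mathcal E^2/\mathcal E^2$, up to a unit.
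\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Choose $d_1$ by Lemma~\ref{lem:descent}, and a family prepared for both $\chi$ and $\chi_{d_1}$. By two applications of Proposition~\ref{prop:generic}, we may assume that it is generic for both.

Consider first $\chi_{d_1}$. Up to units, its triple specializes to that of Proposition~\ref{prop:base}. Hence $x_\infty\ne0$ and $\det M_\infty=0$. By genericity the entries of $\adj(M_\infty)$ are coprime. So $M_\infty$ has corank one, and its ratio $Q$ lies in $R_\infty$, because $Q\adj(M_\infty)=x_\infty y_\infty$ is integral. The specialization of $Q$ is a unit by Proposition~\ref{prop:base}, so $Q$ is a unit. Coprimality also gives $\adj(\overline M_\infty)\ne0$. Thus $\chi_{d_1}$ is primitive.

By Lemma~\ref{lem:congruence}, the trivial character is primitive, and then so is $\chi$. For $\chi$ we therefore have $x_\infty\ne0$ and $\det M_\infty=0$. Genericity again gives $x_\infty y_\infty=Q\adj(M_\infty)$ with $Q\in R_\infty$. The reduction $\overline Q$ is the residual ratio, which is a unit. Hence $Q$ is a unit. Now set all $t_i$ to zero.
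\end{proof}

\subsection{The main conjecture and the converse}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:identity} in the ordinary case, with $d_0=1$, $\chi=1$ and $R=\Lambda$. Both $x$ and $y$ come from $\kappa_\infty\ne0$. Hence $\adj(M)\ne0$, and $M$ has corank one.

Over $K_j$, our local conditions differ from the Kummer conditions only above $2N^+$. As in the proof of Proposition~\ref{prop:base}, the differences are measured by component groups above $N^+$, and by groups of points over residue fields, and their duals, above $2$. The primes above $2$ are eventually totally ramified in $K_\infty$. A split prime $v\mid N^+$ is finitely decomposed, because $u_v$ has infinite order. So the total order of these groups is bounded in $j$. Passing to the limit, $\ker M$ and $\ker M^t$ are identified with submodules of finite index in $\mathfrak S$ and $\mathfrak S^\iota$, in some order. Likewise $\operatorname{coker}M$ agrees with $\mathfrak X$ or $\mathfrak X^\iota$ up to finite modules. The choice depends on conventions and does not affect \eqref{eq:MC}. In particular both ranks are one.

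Each of the two kernels is generated by a vector with coprime entries. Hence the right side of \eqref{eq:MC} is generated by $\gcd(x)\gcd(y)$. Localizing at height-one primes shows that the left side is generated by the greatest common divisor of the entries of $\adj(M)$. These agree by Theorem~\ref{thm:identity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
A ring class character of $2$-power order is tame at odd primes, and is unramified at the odd primes dividing $D$. At an odd inert prime its restriction to inertia factors through a cyclic group, and by hypothesis it is trivial or quadratic. Thus $\chi=\chi_{d_0}\chi'$, where $d_0$ is composed of the odd inert primes dividing $c$, and $\chi'$ is admissible.

If $c$ is odd, apply Theorem~\ref{thm:identity} to $\chi'$ in the unramified case. If $c$ is even, apply it in the ordinary case and specialize at the trivial character of $\Gamma$. In the latter case the term of lower conductor in the stabilized point has zero $\chi'$-component. In both cases we obtain a triple over $\cO$ in which $x$ and $y$ are the Kummer classes of $y_\chi$ and $y_{\chi^{-1}}$, in some order and up to nonzero scalars.

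The local conditions agree with the Kummer conditions after inverting $2$, so $M$ has corank $s_2(E,\chi)$. This is positive because $\det M=0$. It equals one exactly when $\adj(M)\ne0$, that is, when $xy\ne0$. The values of $\chi$ and $\chi^{-1}$ are conjugate over $\Q$, so $y_\chi$ and $y_{\chi^{-1}}$ vanish together. The last equivalence is \eqref{eq:GZ}.
\end{proof}

\section{Quadratic twists over a quadratic field}
\begin{proof}[Proof of Theorem~\ref{thm:goldfeld}]
Partition $\Xi$ according to the local components at the places dividing $2Nd_F\infty$. The classes have equal density \cite{Wood}. Since $\Gal(F(V)/F)\simeq S_3$, Smith's theorem \cite[Theorem 2.14 and Example 3.3]{Smith} applies to each class. It shows that $\Sel_{2^\infty}(E^\xi/F)$ has corank at most one outside a set of density zero.

Put $\rho_\xi=\operatorname{Ind}_F^\Q\xi$ and $\eta=\det\rho_\xi$. As a character of the id\`eles of $\Q$,
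\begin{equation}\label{eq:det}
\eta=\eta_F\cdot\xi|_{\mathbb A_\Q^\times},
\end{equation}
where $\eta_F$ is the character of $F$. The restriction of $\eta$ to $G_F$ is the product of $\xi$ and its conjugate. Discard the $\xi$ whose conductor is stable under conjugation away from $3$; they have density zero. For the others, the image of $\rho_\xi$ is dihedral of order eight, and $\eta$ does not have conductor $3$ or $4$. The kernel of $\eta$ in this image is the cyclic subgroup of order four. If $K$ is the field of $\eta$, it follows that $\rho_\xi=\operatorname{Ind}_K^\Q\chi$ for a ring class character $\chi$ of order four.

Let $c$ be the conductor of $\chi$. The Artin conductor of $\rho_\xi$ is
\[
|d_F|\cdot N_{F/\Q}(\operatorname{cond}\xi)=|D|\,c^2 .
\]
By \eqref{eq:det}, $D$ and $d_F$ have the same valuation at each prime dividing $2Nd_F$. Hence $(D,N)=1$ and $(c,2Nd_F)=1$. The character $\chi^2$ cuts out $KF/K$, so it can ramify only above $d_F$. It is therefore unramified everywhere.

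Suppose that $K$ is imaginary and satisfies \Heeg. By Frobenius reciprocity, the $2^\infty$-Selmer corank of $E^\xi/F$ is $s_2(E,\chi)$, the rank of $E^\xi(F)$ is the multiplicity of $\chi$ in $E(H_c)\otimes\mathbf C$, and $L(E^\xi/F,s)=L(E/K,\chi,s)$. If the corank is at most one, Theorem~\ref{thm:converse} gives $y_\chi\ne0$. Both ranks are then one, and $\Sha(E^\xi/F)[2^\infty]$ is finite. By \cite[Theorem 3.2]{NekES}, the nonvanishing of $y_\chi$ also makes the $\chi$-part of $\Sha$ over the field of $\chi$ finite, provided that $E$ has no complex multiplication over that field. This proviso holds because the field is unramified at $N$. Restriction to it is injective on the odd part of $\Sha(E^\xi/F)$. Thus \eqref{eq:rankone} holds for all such $\xi$ outside a set of density zero.

For (1), impose $\xi(\ell\cO_F)=\eta_F(\ell)$ for every $\ell\mid N$. If $F$ is real, require also that $\xi$ be nontrivial at exactly one real place. These conditions define a nonempty union of classes. By \eqref{eq:det}, they make $K$ imaginary and split at every $\ell\mid N$, so \Heeg\ holds.

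For (2), the field $K$ is always imaginary, and each value of $\eta(N)=\eta_F(N)\xi(N\cO_F)$ occurs with density $1/2$. If $\eta(N)=1$, the hypotheses on $E$ give \Heeg, and the preceding argument applies. If $\eta(N)=-1$, the root number of $E^\xi/F$ is $-\eta(N)=1$. The $2$-parity conjecture holds for an elliptic curve over any quadratic extension of a field of definition \cite[Corollary 4.8]{DD}. It therefore holds for $E$ over $F$ and over the field of $\xi$, and so for $E^\xi/F$. The Selmer corank is then even. By Smith's theorem it is zero outside a set of density zero, and $E^\xi(F)$ is finite.
\end{proof}

\end{document}
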